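# Triple products in the universal family of level one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kato's explicit reciprocity law produces the product of an Eisenstein series with the Eisenstein family over weight space. We replace the first factor by any newform $g$, and the second by the family of all $p$-adic eigenforms of tame level one. Projecting to an ordinary newform $f$ gives a triple product $p$-adic $L$-function. We prove that its $\mu$-invariant vanishes, for every prime $p$.

We deduce non-vanishing theorems that are uniform in $f$ and $g$. If $f$ is ordinary at $2$ and its weight is dominant, then $L(\frac12,\bar f\times g\times h)\neq0$ for all but $O(\sqrt m)$ eigenforms $h$ of level one and weight $m$. In the balanced range we obtain non-torsion diagonal cycles for every pair $(f,g)$ with the same character and $f$ ordinary at $p\ge5$.

**Contents.** 1. Introduction. 2. Multiplication by forms of level one. 3. A family of $p$-adic periods. 4. Uniform non-vanishing.

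## 1. Introduction

### 1.1. Notation

Fix a prime $p$, an integer $N\ge1$ prime to $p$, and an embedding of $\overline{\mathbb Q}\subset\mathbb C$ in $\overline{\mathbb Q}_p$. Let $L$ be a finite extension of $\mathbb Q_p(\zeta_N)$, enlarged when necessary, with ring of integers $\mathcal O$ and uniformizer $\varpi$. For an $\mathcal O$-module $M$, put $\overline M=M\otimes_{\mathcal O}\overline{\mathbb F}_p$. Put $G=\mathrm{SL}_2(\mathbb Z/N)$.

#### $p$-adic modular forms

Let $M_k$ be the $\mathcal O$-module of $p$-adic modular forms of weight $k\in\mathbb Z$ and level $\Gamma(N)$, and let $S_k$ be the submodule of cusp forms [Katz]. The group $G$ acts on both. The module $S_k(1)=S_k^G$ consists of Serre's $p$-adic cusp forms of level one [Se]. Let $e$ be the ordinary projector, and put $S_k^{\rm ord}=eS_k$.

Put $\theta=q\,d/dq$. For $w=\sum a_nq^{n/N}$, put $w^{[p]}=\sum_{p\nmid n}a_nq^{n/N}$. We call $w$ *depleted* if $w=w^{[p]}$. The operators $e$, $\theta$ and $w\mapsto w^{[p]}$ commute with $G$. On depleted forms, $\theta^t$ is defined for every $t\in\mathbb Z$ and raises the weight by $2t$.

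Let $S_j^0(1)$ be the depleted part of $S_j(1)$. Let $\mathbb T_j$ be the completed algebra generated on it by the $T_n$ with $p\nmid n$. The pairing $(T,h)\mapsto a_1(Th)$ identifies $\mathbb T_j$ with $\mathrm{Hom}_{\mathcal O}(S_j^0(1),\mathcal O)$.

#### Classical modular forms

For even $m$, let $\mathcal B_m$ be the set of normalized cuspidal eigenforms of weight $m$ for $\mathrm{SL}_2(\mathbb Z)$. It has $m/12+O(1)$ elements. All $L$-functions have centre $\frac12$.

**Definition 1.1.** A pair $(f,g)$ is *admissible* if the following hold.

1. $f$ is a cuspidal newform whose coefficient $a_p(f)$ is a $p$-adic unit. Its weight $k$ is at least $2$, and at least $3$ if $p\le3$.
2. $g$ is a cuspidal newform of weight $l\ge1$, or the Eisenstein series of weight $l=1$ attached to the trivial character and an odd primitive character.
3. The levels $N_f$ and $N_g$ divide $N$, and $f$ and $g$ have the same character $\chi$ modulo $N$.

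In particular $k\equiv l\pmod 2$. There is no condition on $a_p(g)$ or on the residual Galois representations.

### 1.2. Kato's Euler system and the $\mu$-invariant

Wang [Wa] deforms Kato's Euler system [Kato] over weight space. He shows that its dual exponential is the product of an Eisenstein series with a family of Eisenstein series. By Rankin's method, the component of such a product along an ordinary newform $f$ is a product of two values of the cyclotomic $p$-adic $L$-function of $f$.

For irreducible residual representations, Greenberg's conjecture predicts that this $L$-function is non-zero modulo $\varpi$. For a given elliptic curve over $\mathbb Q$, this is now known on the trivial branch for all but finitely many $p$ [G]. Paşol and Ţurcaş [PT] have results for other newforms at large primes. The general case is open.

**We do not prove Greenberg's conjecture.** The Eisenstein family of level one is a closed subspace of $\mathrm{Spec}\,\mathbb T_j$, and we prove the analogue of the conjecture for the whole of $\mathrm{Spec}\,\mathbb T_j$. Our argument does not control the restriction to the Eisenstein family. In exchange, it applies to every prime and allows the fixed factor to be a cusp form.

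### 1.3. A family of $p$-adic periods over the Hecke algebra of level one

A submodule $W\subset M_l$ is *saturated* if $M_l/W$ is torsion-free.

**Theorem 1.2** (Corollary 2.5). *Let $k\equiv l\pmod 2$. Let $W\subset M_l$ be a saturated $G$-stable submodule of finite rank, consisting of depleted forms. Then the map*
$$S^0_{k-l}(1)\longrightarrow \mathrm{Hom}_G(W,S_k^{\rm ord}),\qquad h\longmapsto\bigl(w\mapsto e(wh)\bigr),$$
*is surjective.*

Let $(f,g)$ be admissible, and put $g'(z)=g(Nz/N_g)$. In §3 we choose a linear form $\lambda$ on the ordinary forms of level $N$, with the same Hecke eigenvalues as $f$. We normalize it by means of the lattice on the right in Theorem 1.2. Then we define $\mathcal L_{f,g}\in\mathbb T_{k-l}$ by
$$\mathcal L_{f,g}(h)=\lambda\bigl(e(g'h)\bigr),\qquad h\in S^0_{k-l}(1).$$
When $N=1$, the form $\lambda$ is the projection to $f$ multiplied by its congruence number. This is Hida's usual normalization.

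**Theorem 1.3** (Theorem 3.2). *For every prime $p$ and every admissible pair, $\mathcal L_{f,g}\not\equiv0\pmod\varpi$.*

**Remark 1.4.** The construction of $\mathcal L_{f,g}$ is not new. It is Hida's $p$-adic Rankin method, applied to triple products by Harris–Tilouine [HT], Darmon–Rotger [DR] and Hsieh [Hs]. Loeffler [Lo] observed that the non-dominant forms can vary in universal deformation families.

Our contribution is the non-vanishing, with $h$ confined to tame level one whatever the levels of $f$ and $g$. The proof is an equivariant form of the splitting argument behind strong $F$-regularity, a notion due to Hochster and Huneke [HH].

### 1.4. Central values

**Theorem 1.5.** *There is an integer $m_0=m_0(N,p)$ with the following property. Let $(f,g)$ be admissible, and let $m$ be even with $m_0\le m\le k-l$.*

1. *There is an $h\in\mathcal B_m$ with $L(\frac12,\bar f\times g\times h)\ne0$.*
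2. *If $p=2$, this holds for all but $O_N(m^{1/2})$ elements of $\mathcal B_m$.*
3. *If $p=3$, it holds for all but $O_N(m^{\alpha})$ elements of $\mathcal B_m$, where $\alpha<1$ is an absolute constant.*

The constants do not depend on $f$, $g$, $k$ or $l$. The conductor of the $L$-function may therefore be arbitrarily large compared with the size of the family.

By (2), if $m$ is large, almost every $h\in\mathcal B_m$ works simultaneously for any given $o(\sqrt m)$ pairs of level dividing $N$. Taking $g$ to be an Eisenstein series gives the following statement.

**Corollary 1.6.** *Let $N$ be odd. Let $f$ be a newform of level dividing $N$ and odd weight $k>m$, ordinary at a prime above $2$. Then $L(\frac12,f\times h)\neq0$ for all but $O_N(m^{1/2})$ forms $h\in\mathcal B_m$.*

### 1.5. Diagonal cycles

Call $(k,l,m)$ *balanced* if each of the three weights is at least $2$ and is smaller than the sum of the other two. For $N\geq5$ there is then a generalized Gross–Kudla–Schoen cycle $\Delta_{k,l,m}$. It is a null-homologous cycle on a product of three Kuga–Sato varieties over $X_1(N)$ [DR].

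**Theorem 1.7.** *Let $p\ge5$ and $N\ge5$. Let $(f,g)$ be admissible, and let $m\ge m_0(N,p)$ be even with $(k,l,m)$ balanced. Then there is an $h\in\mathcal B_m$ such that the $(\bar f,g,h)$-component of the $p$-adic Abel–Jacobi image of $\Delta_{k,l,m}$ is non-zero.*

For example, $f$ may be the newform of an elliptic curve with good ordinary reduction at $p$. The theorem then applies to every $g\in\mathcal B_m$, as soon as $m\ge m_0$.

**Remark 1.8.** Feigon–Whitehouse [FW] and Guan [Gu] prove non-vanishing of central triple product values by averaging over two of the three forms. Here two forms are prescribed and only one varies. Parts (2) and (3) of Theorem 1.5 use the description of the Hecke algebra modulo $2$ by Nicolas and Serre [NS], and modulo $3$ by Medvedovsky [Me].

## 2. Multiplication by forms of level one

### 2.1. The ordinary locus

In this section we assume $N\ge3$. The results for $N\le2$ follow by passing to a multiple of $N$.

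Let $X/\mathcal O$ be the compactified modular curve of full level $N$ with Weil pairing $\zeta_N$. It is smooth and proper, with geometrically connected fibres. Let $D$ be the divisor of cusps and $\omega$ the Hodge bundle. Let $\mathfrak X$ be the affine formal scheme obtained by removing the supersingular points. Then
$$M_k=H^0(\mathfrak X,\omega^k),\qquad S_k=H^0(\mathfrak X,\omega^k(-D)),\qquad \Omega^1_{\mathfrak X}\simeq\omega^2(-D).$$

Let $P>1$ be a power of $p$ with $P\equiv1\pmod N$. We use the following facts from [Katz].

- Division by the canonical subgroup of order $P$ defines a morphism $\varphi:\mathfrak X\to\mathfrak X$ over $\mathcal O$.
- This morphism commutes with $G$, is finite flat of degree $P$, and lifts the relative Frobenius of degree $P$.
- The dual isogeny is étale, and gives a $G$-equivariant isomorphism $\varphi^*\omega\simeq\omega$.

Tensor the trace $\varphi_*\Omega^1_{\mathfrak X}\to\Omega^1_{\mathfrak X}$ with $\omega^{k-2}$. This gives a $G$-equivariant map
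$$U_P:\varphi_*\bigl(\omega^k(-D)\bigr)\to\omega^k(-D),\qquad \sum a_nq^{n/N}\mapsto\sum a_{Pn}q^{n/N}.$$

We have $e=\lim U_P^{n!}$. By Hida theory ([Hi1], and [BP] for arbitrary $p$), $S_k^{\rm ord}$ has finite rank and $U_P$ is invertible on it. Its reduction, as a space of $q$-expansions, depends only on $k$ modulo $p-1$. For $k$ as in Definition 1.1, it consists of classical forms of level $\Gamma(N)\cap\Gamma_0(p)$.

### 2.2. Three lemmas

**Lemma 2.1.** *The map $h\mapsto(w\mapsto U_P(wh))$ is a $G$-equivariant isomorphism*
$$S_{k-l}\xrightarrow{\ \sim\ }\mathrm{Hom}_{\mathcal O_{\mathfrak X}}\bigl(\varphi_*\omega^l,\ \omega^k(-D)\bigr).$$

*Proof.* Apply duality to the finite flat morphism $\varphi$ between smooth formal curves. Through the trace, it identifies the right side with the sections of
$$\omega^{-l}\otimes\Omega^1_{\mathfrak X}\otimes\varphi^*\omega^{k-2}\simeq\omega^{k-l}(-D).\qquad\square$$

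**Lemma 2.2.** *Let $W\subset M_l$ be saturated of finite rank. If $P$ is large enough, the map*
$$\iota:W\otimes_{\mathcal O}\mathcal O_{\mathfrak X}\to\varphi_*\omega^l,\qquad w\otimes a\mapsto\varphi^*(a)\,w,$$
*is a split injection of vector bundles.*

*Proof.* Since $\mathfrak X$ is affine, it suffices to prove injectivity on the fibre at each $x\in\mathfrak X(\overline{\mathbb F}_p)$. Let $y$ be the unique point with $\varphi(y)=x$. The fibre of $\varphi_*\omega^l$ at $x$ is $\omega^l_y/\mathfrak m_y^P\omega^l_y$, computed on $X_{\overline{\mathbb F}_p}$. So we must show that no non-zero element of $\overline W$ vanishes to order at least $P$ at $y$.

As $W$ is saturated, $\overline W$ injects into the sections of $\omega^l$ over the ordinary locus of $X_{\overline{\mathbb F}_p}$. It has finite dimension. Hence it lies in $H^0(X_{\overline{\mathbb F}_p},\omega^l(Z))$ for some divisor $Z$ supported on the supersingular points. The curve is irreducible, so a non-zero section of $\omega^l(Z)$ has at most $\deg\omega^l(Z)$ zeros. Any $P$ larger than this degree will do. $\square$

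**Lemma 2.3.** *Put $G'=G/\{\pm1\}$ and $R=H^0(\mathfrak X,\mathcal O_{\mathfrak X})$. There is an $a\in R$ with $\sum_{\gamma\in G'}\gamma a=1$.*

*Proof.* We first check that stabilizers in $G'$ of points of $\mathfrak X(\overline{\mathbb F}_p)$ have order prime to $p$. The stabilizer of a cusp has order $N$. The stabilizer of a point corresponding to an ordinary elliptic curve $E$ is $\mathrm{Aut}(E)/\{\pm1\}$. This group has order $1$, $2$ or $3$. It is trivial if $p\le3$, because $j=0=1728$ is then supersingular.

Given such a point $x$, choose a function in $\overline R$ equal to $1$ at $x$ and to $0$ on the rest of the orbit of $x$. Its trace takes the value $|\mathrm{Stab}(x)|\neq0$ at $x$.

The traces thus form an ideal of $\overline R^{G'}$ with no common zero. Since $\overline R$ is integral over $\overline R^{G'}$, this ideal contains $1$. By linear algebra, $1$ is already a trace from $R/\varpi$. Some element of $R$ therefore has a trace that is a unit. Divide it by its trace. $\square$

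The order of $G$ itself may be divisible by $p$.

### 2.3. Surjectivity

**Theorem 2.4.** *Let $k\equiv l\pmod2$, and let $W\subset M_l$ be saturated, $G$-stable and of finite rank. Let $P$ be as in Lemma 2.2. For every $\Phi\in\mathrm{Hom}_G(W,S_k)$ there is an $h\in S_{k-l}(1)$ such that*
$$\Phi(w)=U_P(wh)\qquad\text{for all }w\in W.$$

*Proof.* View $\Phi$ as a morphism $W\otimes\mathcal O_{\mathfrak X}\to\omega^k(-D)$. By Lemma 2.2, there is a morphism $\Psi:\varphi_*\omega^l\to\omega^k(-D)$ with $\Psi\circ\iota=\Phi$.

Since $k-l$ is even, $-1$ acts trivially on the module of morphisms $\varphi_*\omega^l\to\omega^k(-D)$. With $a$ as in Lemma 2.3, put
$$\Psi'=\sum_{\gamma\in G'}\gamma(a\Psi).$$
This morphism is $G$-invariant. As $\iota$ and $\Phi$ are equivariant,
$$\Psi'\circ\iota=\sum_{\gamma\in G'}\gamma(a)\,\Phi=\Phi.$$
By Lemma 2.1, $\Psi'$ is given by an element $h\in S_{k-l}^G$. $\square$

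**Corollary 2.5.** *Suppose moreover that $W$ consists of depleted forms. Then every $\Phi\in\mathrm{Hom}_G(W,S_k^{\rm ord})$ has the form $w\mapsto e(wh)$ with $h\in S^0_{k-l}(1)$.*

*Proof.* Apply the theorem to $U_P\circ\Phi$. We obtain $h$ with $U_P\Phi(w)=U_P(wh)$. Applying $e$ and cancelling $U_P$ gives $\Phi(w)=e(wh)$.

If a sum of two integers is divisible by $p$ and one of them is prime to $p$, so is the other. Hence, for any forms $w$ and $h$,
$$U_P(w^{[p]}h)=U_P(w^{[p]}h^{[p]})=U_P(wh^{[p]}).\tag{1}$$
So we may replace $h$ by $h^{[p]}$. $\square$

## 3. A family of $p$-adic periods

### 3.1. Test vectors

Let $(f,g)$ be admissible. Put $g'(z)=g(Nz/N_g)$ and $w_g=(g')^{[p]}$, and let
$$W_g=M_l\cap L[G]\,w_g,\qquad \mathcal H=\mathrm{Hom}_G(W_g,S_k^{\rm ord}).$$
The module $W_g$ satisfies the hypotheses of Corollary 2.5.

Let $B\subset G$ be the upper triangular subgroup. Let $S_k^{\rm ord}(\chi)$ be the submodule on which $B$ acts through $\chi$. It consists of the ordinary forms of level $\Gamma_0(Np)$ and character $\chi$.

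An *$f$-functional* is a linear map $\lambda:S^{\rm ord}_k(\chi)\to L$ such that $\lambda\circ T_n=a_n(f)\lambda$ for all $n$ prime to $Np$. It defines a linear map
$$\Lambda:\mathcal H\to L,\qquad \Lambda(\Phi)=\lambda(\Phi(w_g)).$$
We call $\lambda$ *normalized* if $\Lambda(\mathcal H)=\mathcal O$.

**Lemma 3.1.** *A normalized $f$-functional exists.*

*Proof.* Since $\mathcal H$ has finite rank, it suffices to find $\lambda$ with $\Lambda\ne0$. All the forms involved are classical, with algebraic coefficients in suitable bases. We may therefore work over $\mathbb C$.

Let $I$ be the representation of $G$ induced from the character $\chi$ of $B$. Let $\psi$ be the character by which the upper unipotent subgroup acts on $q^{1/N}$. It is faithful.

We claim that $\psi$ occurs exactly once in $I$. Decompose $I$ according to the unipotent orbits on $B\backslash G=\mathbb P^1(\mathbb Z/N)$. The points $(c:d)$ with $c$ a unit form one free orbit, which contributes the regular representation. If a prime $\ell\mid N$ divides $c$, then $\left(\begin{smallmatrix}1&N/\ell\\0&1\end{smallmatrix}\right)$ fixes the row $(c,d)$. That orbit contributes no faithful character. This proves the claim.

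Let $\tau$ be the irreducible constituent of $I$ containing $\psi$, and let $e_\tau\in\mathbb C[G]$ be its central idempotent. The representation $\tau$ occurs once in $I$.

The space $\mathbb C[G]w_g$ is a quotient of $I$. By Atkin–Lehner theory, the translate of $g'$ by $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ is a non-zero multiple of $\sum\overline{a_n(g)}q^{n/N}$. Its coefficient of $q^{1/N}$ is non-zero, and this remains true after depletion. So $\psi$ occurs in $\mathbb C[G]w_g$, and $e_\tau w_g\neq0$.

Let $f_\alpha$ be the ordinary $p$-stabilization of $f$, and put $f'(z)=f_\alpha(Nz/N_f)$. Since $f_\alpha^{[p]}=f^{[p]}$, the same argument gives $e_\tau(f')^{[p]}\neq0$. Hence $e_\tau f'\ne0$.

Both $e_\tau w_g$ and $e_\tau f'$ are images of the same vector of $\tau\subset I$ under injective $G$-maps. There is therefore a $G$-map
$$\Phi:\mathbb C[G]w_g\to\mathbb C[G]f'\qquad\text{with}\qquad\Phi(w_g)=e_\tau f'.$$
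The Petersson product $\lambda=\langle\,\cdot\,,f'\rangle$ is an $f$-functional. The action of $G$ is unitary, so
$$\lambda(\Phi(w_g))=\langle e_\tau f',e_\tau f'\rangle\neq0.\qquad\square$$

### 3.2. Vanishing of the $\mu$-invariant

Fix a normalized $\lambda$. For $h\in S^0_{k-l}(1)$, let $\Phi_h\in\mathcal H$ be the map $w\mapsto e(wh)$. By (1),
$$\mathcal L_{f,g}(h)=\lambda(e(g'h))=\lambda(e(w_gh))=\Lambda(\Phi_h).\tag{2}$$

**Theorem 3.2.** *The linear form $\mathcal L_{f,g}$ maps $S^0_{k-l}(1)$ onto $\mathcal O$. It is thus an element of $\mathbb T_{k-l}$ that is not divisible by $\varpi$.*

*Proof.* The map $h\mapsto\Phi_h$ is onto $\mathcal H$ by Corollary 2.5, and $\Lambda(\mathcal H)=\mathcal O$. $\square$

### 3.3. Classical specializations

Let $m$ be even, and put $t=(k-l-m)/2\in\mathbb Z$. For a classical cusp form $h$ of level one and weight $m$, put
$$I_p(f,g,h)=\mathcal L_{f,g}(\theta^th^{[p]}).$$
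If $h\in\mathcal B_m$, this is the value of $\mathcal L_{f,g}$ at the point of $\mathrm{Spec}\,\mathbb T_{k-l}$ defined by the eigenform $\theta^th^{[p]}$.

**Proposition 3.3.** *If $h\in\mathcal B_m$, $m\le k-l$ and $I_p(f,g,h)\ne0$, then $L(\frac12,\bar f\times g\times h)\neq0$.*

*Proof.* Here $t\ge0$, and $h^{[p]}$ is classical of level $p^2$. Let $\delta$ be the Maass–Shimura operator, and let $F$ be the holomorphic projection of $g'\,\delta^th^{[p]}$. Then $e(F)=e(g'\,\theta^th^{[p]})$ [Hi2, Chapter 10]. So $\lambda(eF)\ne0$, and $F$ has a non-zero $f$-isotypic component.

This means that the trilinear period is non-zero on $\bar\pi_f\otimes\pi_g\otimes\pi_h$, where $\pi_f,\pi_g,\pi_h$ are the associated automorphic representations.

If $g$ is cuspidal, the non-vanishing of this period implies that of the central value, by the theorem of Harris and Kudla [HK]; see also [Ic].

If $g$ is Eisenstein, the period is a Rankin–Selberg integral, and hence a multiple of $L(\frac12,\bar f\times h)$. In that case $L(\frac12,\bar f\times g\times h)=|L(\frac12,f\times h)|^2$. $\square$

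In the balanced range we use the $p$-adic Gross–Zagier formula of Darmon and Rotger, in the following form ([DR, §3]; see also [BSV]).

**Proposition 3.4.** *Let $p\ge5$ and $N\geq5$, let $(k,l,m)$ be balanced, and let $h\in\mathcal B_m$. Let $\eta_\lambda$ be the unit-root de Rham class that represents $\lambda$ under Poincaré duality. Then*
$$\mathrm{AJ}_p(\Delta_{k,l,m})(\eta_\lambda\otimes\omega_{g'}\otimes\omega_h)=c\cdot\lambda\bigl(e(\theta^tw_g\cdot h)\bigr),$$
*where $c$ is a non-zero product of elementary constants and Euler factors at $p$.*

If $n$ and $n'$ are prime to $p$ and $n+n'\equiv0\pmod{p^r}$, then $n^t\equiv(-n')^t\pmod{p^r}$. Letting $r$ tend to infinity gives
$$e(\theta^tw_g\cdot h)=(-1)^t\,e(w_g\cdot\theta^th^{[p]}).$$
So the right side in Proposition 3.4 equals $\pm c\,I_p(f,g,h)$.

## 4. Uniform non-vanishing

### 4.1. Preliminaries

We identify modular forms modulo $p$, of all weights, with their $q$-expansions in $\overline{\mathbb F}_p[[q^{1/N}]]$.

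**Lemma 4.1.** *As $g$ varies over the forms allowed in Definition 1.1, of all weights, the spaces $\overline W_g$ span a space $\mathcal E$ of finite dimension.*

*Proof.* The substitution $z\mapsto Nz$ takes forms of level $\Gamma(N)$ to forms of level $\Gamma_1(N^2)$. It sends the $G$-translates of $g'$ into the sum of the eigenspaces with eigenvalues $\varepsilon(n)a_n(g)$ for $(n,N)=1$, where $\varepsilon$ runs over the characters modulo $N$. By newform theory, this sum has dimension at most some $b=b(N)$.

Deplete this sum, take the forms with integral $q$-expansion, and reduce. We obtain a space $V_g$ of dimension at most $b$ that contains the image of $\overline W_g$.

Let $\mathbf T$ be the $p$-adic Hecke algebra of tame level $\Gamma_1(N^2)$ and all weights, generated by the operators away from $Np$. It is a finite product of complete noetherian local rings with finite residue fields [Em, §2]. The space $V_g$ is a module over
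$$\mathbf R=(\mathbf T\otimes_{\mathbb Z_p}\overline{\mathbb F}_p)[U_\ell:\ell\mid N].$$

Only finitely many maximal ideals of $\mathbf R$ occur in the spaces $V_g$. Indeed, there are finitely many residual Galois representations. Moreover, a non-zero eigenvalue of $U_\ell$ is an eigenvalue of a lift of Frobenius at $\ell$ in the corresponding representation.

Let $J$ be the intersection of these maximal ideals. Then $J^b$ kills every $V_g$, and $\mathbf R/J^b$ has finite dimension. A depleted form $w$ is determined, apart from its constant term which is zero, by the linear form $T\mapsto a_1(Tw)$ on $\mathbf R$. So the span of all the $V_g$ embeds in the dual of $\mathbf R/J^b$. $\square$

Let $C_m$ be the $\overline{\mathbb F}_p$-span of the reductions of the classical cusp forms of level one and weight $m$ with integer coefficients. We recall the following facts from [Se].

- For even $j$, the space $\overline{S_j(1)}$ depends only on $j$ modulo $p-1$.
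- Each of its finite-dimensional subspaces lies in $C_m$ for all sufficiently large even $m\equiv j\pmod{p-1}$.
- For $p\le3$, the space $C_m$ has basis $\Delta,\Delta^2,\dots,\Delta^{|\mathcal B_m|}$, where $\Delta$ is the discriminant form.

### 4.2. Arbitrary primes

**Proposition 4.2.** *For each even $j$ there is a finite-dimensional subspace $H_j\subset\overline{S^0_j(1)}$, depending only on $N$, $p$ and $j$ modulo $p-1$, with the following property. For every admissible pair with $k-l=j$, the reduction $\overline{\mathcal L}_{f,g}$ is non-zero on $H_j$.*

*Proof.* Let $\mathcal S$ be the sum of the spaces $\overline{S^{\rm ord}_k}$ over all $k$. It has finite dimension. Consider the map
$$\rho:\overline{S^0_j(1)}\to\mathrm{Hom}(\mathcal E,\mathcal S),\qquad h\mapsto\bigl(w\mapsto e(wh)\bigr).$$
By Lemma 4.1, its target has finite dimension. Choose a finite-dimensional subspace $H_j$ that maps onto the image of $\rho$.

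Now let $(f,g)$ be admissible with $k-l=j$. A $G$-map $W_g\to S^{\rm ord}_k$ that vanishes modulo $\varpi$ is $\varpi$ times a $G$-map. So $\overline{\mathcal H}$ injects into $\mathrm{Hom}(\overline W_g,\mathcal S)$.

Since $\overline W_g\subset\mathcal E$, formula (2) shows that $\overline{\mathcal L}_{f,g}$ vanishes on $\ker\rho$. It is non-zero by Theorem 3.2. Hence it is non-zero on $H_j$. $\square$

Modulo $p$, the operator $\theta^t$ on depleted forms depends only on $t$ modulo $p-1$. So there are only finitely many spaces $\theta^{-t}H_j$. We may therefore fix $m_0=m_0(N,p)$ such that
$$\theta^{-t}H_j\subset C_m\qquad\text{whenever $m\ge m_0$ is even and }j=m+2t.\tag{3}$$

**Theorem 4.3.** *Let $(f,g)$ be admissible, and let $m\ge m_0$ be even. There is an $h\in\mathcal B_m$ with $I_p(f,g,h)\neq0$.*

*Proof.* By Proposition 4.2 and (3), the linear form $h\mapsto\overline{\mathcal L}_{f,g}(\theta^th^{[p]})$ is non-zero on $C_m$. It is the reduction of $I_p(f,g,\cdot)$. So $I_p(f,g,\cdot)$ is non-zero on the space of cusp forms of weight $m$, of which $\mathcal B_m$ is a basis. $\square$

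Together with Propositions 3.3 and 3.4, this proves Theorem 1.5(1) and Theorem 1.7.

### 4.3. The primes $2$ and $3$

Let $p\in\{2,3\}$. Modulo $p$, the series $\Delta/q=\prod(1-q^n)^{24}$ is a power series in $q^p$. So the depleted forms of level one modulo $p$ are spanned by the $\Delta^a$ with $p\nmid a$. Call this space $\mathcal F$. Let $\mathcal F_x$ be the span of those $\Delta^a$ with $p\nmid a$ and $a\le x$.

Let $A$ be the completed algebra generated over $\overline{\mathbb F}_p$ by the $T_n$, $p\nmid n$, acting on $\mathcal F$. The next theorem is due to Nicolas and Serre [NS] for $p=2$, and to Medvedovsky [Me] for $p=3$.

**Theorem 4.4.** *The algebra $A$ is a power series ring in two variables. Let $\mathfrak m$ be its maximal ideal. There are constants $C$ and $0<\alpha<1$ such that $\mathfrak m^s\mathcal F_x=0$ for $x\geq1$ and $s\ge Cx^\alpha$. For $p=2$ one may take $\alpha=\frac12$.*

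**Theorem 4.5.** *Let $p\in\{2,3\}$. For every admissible pair and every even $m$,*
$$\#\{h\in\mathcal B_m: I_p(f,g,h)=0\}\ll_N m^\alpha.$$

*Proof.* We may assume $m\ge m_0$. We express the periods as the eigenvalues of a Hecke operator, and then bound the kernel of its reduction.

(i) *The operator.* Let $Y$ be the set of forms with integral $q$-expansion in the $L$-span of the $h^{[p]}$, $h\in\mathcal B_m$. It is a saturated submodule of $\mathcal O[[q]]$ of finite rank. By the $q$-expansion principle, it lies in $S_m^0(1)$.

The linear form $y\mapsto\mathcal L_{f,g}(\theta^ty)$ therefore takes values in $\mathcal O$ on $Y$. Since $Y$ is saturated, the coefficient maps $a_n$ with $p\nmid n$ generate its dual. So this form is a finite sum $\sum_{p\nmid n}c_na_n$ with $c_n\in\mathcal O$.

Put $T=\sum c_nT_n$. Then
$$Th=I_p(f,g,h)\,h\qquad\text{for all }h\in\mathcal B_m.$$
The number to be bounded is the dimension of the kernel of $T$ on the cusp forms of weight $m$. The rank of an operator cannot increase under reduction. So this number is at most $\dim\ker(\overline T\mid C_m)$.

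(ii) *The order of $\overline T$.* By Proposition 4.2 and (3), there is an $h_0\in\theta^{-t}H_{k-l}\subset C_m$ with
$$a_1(\overline Th_0)=\overline{\mathcal L}_{f,g}(\theta^th_0)\ne0.$$
Choose $b=b(N)$ such that $\mathfrak m^b$ kills the finitely many spaces $\theta^{-t}H_j$. Then $\overline T\notin\mathfrak m^b$.

Since $A$ is a power series ring in two variables, each graded piece of $A/(\overline T)$ has dimension less than $b$. Hence
$$\dim A/(\overline T,\mathfrak m^s)\le bs\qquad\text{for all }s\geq1.$$

(iii) *The kernel.* An element $w\in\mathcal F$ is determined by the linear form $T'\mapsto a_1(T'w)$ on $A$. So the kernel of $\overline T$ on $\mathcal F_x$ embeds in the dual of $A/(\overline T,\mathfrak m^s)$, where $s=\lceil Cx^\alpha\rceil$. Its dimension is $O_N(x^\alpha)$.

Put $n=|\mathcal B_m|$, and let $V$ be the operator $q\mapsto q^p$. It commutes with $\overline T$ and sends $\Delta^a$ to $\Delta^{pa}$. Thus
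$$C_m=\bigoplus_{p^i\le n}V^i\mathcal F_{n/p^i},$$
and $\overline T$ preserves each of the independent spaces $V^i\mathcal F$. It follows that
$$\dim\ker(\overline T\mid C_m)\ll_N\sum_{i\ge0}(n/p^i)^\alpha\ll m^\alpha.\qquad\square$$

Together with Proposition 3.3, this proves parts (2) and (3) of Theorem 1.5.

For Corollary 1.6, note that the character of $f$ is odd, because $k$ is odd. Take for $g$ the weight one Eisenstein series attached to the corresponding primitive character, and apply Theorem 4.5 and Proposition 3.3.
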